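\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}

\title{The Transcendence Degree of Three-Term Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if three coprime products of polynomials of degree at most $\delta$ over a field of characteristic $0$ add up to zero, then their factors have transcendence degree $O(\delta)$. The bound depends neither on the number of factors nor on the number of variables, and it is optimal up to the constant. This proves the rank conjecture of Beecken, Mittmann, and Saxena for depth-four identities of top fan-in three and determines the exact order of growth. The proof applies Bogomolov's inequality to sheaves of differentials with fractional poles on a plane section, polarized by a class that is adapted to the singularities of the section. As an application we bound the dimension of the linear span of the factors by $2^{O(\delta)}$.
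\end{abstract}

\section{Introduction}

A sum of a few products of polynomials of low degree can only vanish if the factors are strongly dependent. Quantitative forms of this principle, known as rank bounds, underlie many deterministic algorithms for polynomial identity testing. Consider an identity $T_1+\dots+T_k=0$ in which every $T_i$ is a product of polynomials of degree at most $\delta$. It is called simple if the $T_i$ have no common factor, and minimal if no proper subsum vanishes. For $\delta=1$, rank bounds for such identities go back to Dvir and Shpilka \cite{DS07}. Over $\mathbb R$ the rank is bounded in terms of $k$ alone \cite{KS09,SS13}, and for $k=3$ over $\C$ this is contained in the work of Pereira and Yuzvinsky on pencils with three completely reducible members \cite{PY08}. For arbitrary $\delta$, Beecken, Mittmann, and Saxena \cite{BMS13} defined the rank as the transcendence degree of the factors. They showed that rank bounds yield black-box identity tests, and conjectured that in characteristic $0$ the rank of a simple minimal identity is bounded by a polynomial in $k$ and $\delta$.

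The first nontrivial case is $k=3$. There, the common zeros of any two factors from different terms are zeros of the third term. Gupta \cite{Gup14} proposed to exploit this by means of non-linear Sylvester--Gallai theorems. His program was carried out for $k=3$ and $\delta=2$ by Peleg and Shpilka \cite{PS21}, and for $k=3$ and every $\delta$ by Garg, Oliveira, and Sengupta \cite{GOS25}, whose result is the closest to ours. They bound the dimension of the linear span of the factors by a function of $\delta$. That function comes from the small subalgebras of Ananyan and Hochster \cite{AH20} and grows far too quickly to give the conjecture. In this paper we prove that the largest rank $R(\delta)$ of a simple identity with three terms satisfies
\[
4\delta\;\leq\; R(\delta)\;\leq\; 2^{41}\delta .
\]
Thus the conjecture holds for $k=3$, with the best possible exponent. We have not tried to optimize the constant, and we prove nothing for $k\geq4$.

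The proof takes place on a general plane. Along the curve cut out by a factor $P$, the differential $\dd P$, taken with respect to all variables, spans a line bundle of small degree in a trivial bundle. At a point where several of the curves meet, these lines span at most a plane. If we allow fractional poles in the directions $\dd P$, every triple point therefore increases the second Chern character, and Bogomolov's inequality produces a subsheaf of bounded rank that contains many of the lines. The use of Chern class inequalities for incidence problems is due to Hirzebruch and Kelly \cite{Hir83,Kel86}. Fractional poles were used for this purpose by Langer \cite{Lan03} and, together with Bogomolov's inequality, by Panov \cite{Pan09}. First-order deformations of incidence configurations have been bounded by a different method in \cite{DGOS18}.

The main difficulty is caused by points of high multiplicity. They can absorb almost all intersections of the curves while contributing little to the Chern character. We deal with this by replacing the class of a line with a nef class in which the multiplicities are truncated at a suitable level. The choice of this level is what makes the bound linear.

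The paper is organized as follows. In Section \ref{sec:plane} we introduce the truncated polarizations and find a local normal form for logarithmic differentials along a plane section. In Section \ref{sec:sub} we bound the transcendence degree of an arbitrary family of forms in terms of subsheaves, and construct such subsheaves when there are many multiple points. In Section \ref{sec:id} we show that a three-term identity provides these multiple points, and prove the upper bound (Theorem \ref{thm:main}). Section \ref{sec:app} contains the bound for the linear span and the example giving the lower bound.

\section{Plane Sections of Hypersurface Arrangements}\label{sec:plane}

This section fixes the geometric setting for the rest of the paper. Let $X$ be a complex projective space of dimension at least $2$, and let $V=H^0(X,\cO(1))$. Let $(P_a)_{a\in A}$ be a nonempty finite family of pairwise non-proportional irreducible forms of degrees $\delta_a\leq\delta$. We write $n$ for their transcendence degree, $s=\sum_a\delta_a$ for their total degree, and $\Delta\subseteq X$ for the union of their zero sets.

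\subsection{Infinitely Near Points}

Apply embedded resolution of curves at the generic points of those components of the singular locus of $\Delta$ that have codimension $2$ in $X$. Over the complement of a closed set of codimension at least $3$, this gives a composite $\widetilde X\to X$ of blowups in smooth centers of codimension $2$, such that the strict transform of $\Delta$ is smooth and its total transform has simple normal crossings. Let $\Pi\subseteq X$ be a general plane. By Bertini's theorem its preimage $S\subseteq\widetilde X$ is smooth and transversal to all strata of the total transform, and $S\to\Pi$ is a composite of point blowups. The curves $C_a=\Pi\cap\{P_a=0\}$ are integral and distinct. By the Jacobian criterion, the differentials
\[
\dd P_a\in V\otimes H^0(X,\cO(\delta_a-1))
\]
span a space of dimension $n$ at the generic point of $\Pi$.

Let $\cK$ be the set of points that are blown up. Those lying on $\Pi$ itself are called \emph{proper}, the others \emph{infinitely near}. The proper points are the singular points of $\bigcup_a C_a$, and they are singular on $\Delta$. A point $q'$ is \emph{proximate} to $q$, written $q'\to q$, if it lies on the strict transform of the exceptional curve of $q$. We call a point \emph{special} if it is proximate to a proper point without lying in its first neighborhood.

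Let $H$ be the class of a line and $E_q$ the total transform of the exceptional curve of $q$. These classes are pairwise orthogonal, and $E_q^2=-1$. The irreducible exceptional curves are $E_q-\sum_{q'\to q}E_{q'}$. For $I\subseteq A$ put $C_I=\sum_{a\in I}C_a$, and let $m_q(I)$ be the multiplicity of its strict transform at $q$. We abbreviate $m_q(A)$ to $m_q$. The proximity inequalities and the genus formula read
\begin{equation}\label{eq:basic}
m_q(I)\geq\sum_{q'\to q}m_{q'}(I),\qquad
\sum_{q\in\cK}m_q(a)\big(m_q(a)-1\big)<\delta_a^2 .
\end{equation}
We will also blow up subsets $\cK'\subseteq\cK$ that contain all predecessors of their points. On each of these surfaces we keep the symbols $H$ and $E_q$, and $C_I$ denotes the strict transform. By \eqref{eq:basic} and Noether's formula, on the blowup of $\cK'$ we have
\begin{equation}\label{eq:inter}
-\sum_{q\in\cK'}m_q(a)<C_a^2\leq\delta_a^2,\qquad
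C_a\cdot C_b=\sum_{q\notin\cK'}m_q(a)m_q(b)\quad(a\neq b).
\end{equation}

\begin{lem}\label{lem:nef}
\leavevmode
\begin{enumerate}[label=\alph*)]
\item The sum of the $m_q$ over all special points is at most $\delta s$.
\item For $I\subseteq A$ and $t\geq1$, the class
\[
\Big(\sum_{a\in I}\delta_a\Big)H-\sum_{q\in\cK'}\max\{m_q(I)-t,0\}\,E_q
\]
on the blowup of $\cK'$ is nef.
\end{enumerate}
\end{lem}

\begin{proof}
If $C_a$ passes through a special point over $p$, then it also passes through the first neighborhood of $p$. By the proximity inequality, the $m_q(a)$ at the special points over $p$ then add up to at most $m_p(a)-1$. Summing over $p$ gives at most $\delta_a^2$, which proves a).

For b) we may assume $\cK'=\cK$, because nef classes on surfaces push forward to nef classes. The class is that of the effective divisor $C_I+\sum_q\min\{m_q(I),t\}E_q$, so it suffices to test it on the components. It is non-negative on the exceptional curves by the proximity inequalities, since $m\mapsto\max\{m-t,0\}$ is increasing and superadditive. Its degree on $C_a$ for $a\in I$ is at least $C_a^2+\sum_q m_q(a)$, which is positive by \eqref{eq:inter}.
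\end{proof}

\subsection{Truncated Polarizations}

\begin{defn}
A \emph{level} is a rational number $\tau\geq2$. Given a level, we call $q\in\cK$ \emph{heavy} if $m_q>\tau$, and \emph{light} otherwise. Let $S_\tau$ be the blowup of the heavy points. On $S_\tau$ we put
\[
K=\sum_{q\text{ heavy}}E_q,\qquad
N=C_A+\tau K=sH-\sum_{q\text{ heavy}}(m_q-\tau)E_q .
\]
For $I\subseteq A$ we write
\[
\mu(I)=N\cdot C_I,\qquad h(I)=K\cdot C_I=\sum_{q\text{ heavy}}m_q(I),
\]
and we set $\mu=\mu(A)$ and $h=h(A)$. Pullbacks of $N$ are again denoted by $N$.
\end{defn}

\begin{lem}\label{lem:mass}
The class $N$ is nef, and
\[
0<\mu(a)\leq\delta s\quad(a\in A),\qquad \mu\leq N^2,\qquad N\cdot K\leq h\leq 2\mu/\tau .
\]
\end{lem}

\begin{proof}
Nefness and $\mu(a)>0$ were shown in the proof of Lemma \ref{lem:nef}. The inequalities $\mu(a)\leq\delta_as$ and $0\leq N\cdot K\leq h$ are read off from the second expression for $N$, and $N^2=\mu+\tau N\cdot K$. Finally, \eqref{eq:inter} gives $C_A^2\geq-h$, so that $\mu=C_A^2+\tau h\geq(\tau-1)h$.
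\end{proof}

\subsection{Logarithmic Differentials}\label{subsec:log}

We write $\cV=V\otimes\cO$ for the trivial bundle on any of our varieties. By the Euler sequence, $\Omega_X(1)$ is a subbundle of $\cV$. Where a linear form $\ell$ does not vanish we use it to trivialize $\cO(1)$. Then $\cV=\cO\,\dd\ell\oplus\Omega_X$ and
\[
\dd P_a/P_a=\delta_a\,\dd\ell+\dd\log(P_a/\ell^{\delta_a}).
\]

Let $I\subseteq A$, and choose a set of proper points containing all singular points of $C_I\subseteq\Pi$. Let $\cK'$ consist of these points and all points of $\cK$ over them. We call such a set \emph{adapted to $I$}. Let $S'$ be its blowup, and let $B\subseteq S'$ be the reduced union of $C_I$ and the exceptional curves. Near the exceptional curves, $S'$ agrees with $S\subseteq\widetilde X$, and away from them it agrees with $\Pi\subseteq X$. In both cases $B$ is cut out transversally by a normal crossing divisor of the ambient variety. Adding the ambient $1$-forms with logarithmic poles along this divisor to $\cV$, and restricting to $S'$, we obtain a vector bundle $\cV^{\log}$ with
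\[
\cV\subseteq\cV^{\log}\subseteq V\otimes\C(\Pi).
\]
It is described by the two divisors
\[
Z_1=\sum_{p\in\cK'\text{ proper}}E_p,\qquad G_1=\sum_{q\in\cK'}E_q+B-2Z_1 .
\]

\begin{lem}\label{lem:normal}
\leavevmode
\begin{enumerate}[label=\alph*)]
\item The divisor $G_1$ is effective. Locally on $S'$ there is a basis $e_1,e_2,\dots$ of $\cV$ such that $e_1/xg,\ e_2/x,\ e_3,\dots$ is a basis of $\cV^{\log}$, where $x$ and $g$ are local equations of $Z_1$ and $G_1$.
\item Along every exceptional curve, $e_1$ and $e_2$ span a constant subspace of $V$. Along every exceptional curve contained in $G_1$, so does $e_1$. Along $C_a$ for $a\in I$, the line spanned by $e_1$ contains $\dd P_a$.
\item Suppose numbers $0\leq\sigma_q\leq\frac12$ are given for the infinitely near points $q\in\cK'$, with $\sigma_q=0$ if $q$ is special. Then $C_I+\sum_q\sigma_qE_q\leq G_1$.
\end{enumerate}
\end{lem}

\begin{proof}
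Away from the exceptional curves $C_I$ is smooth, and near $C_a$ we take $e_1=\dd P_a$. Now consider a point over a proper point $p\in\cK'$. Choose coordinates $x,y,z_1,z_2,\dots$ on $X$ at $p$ such that $\Pi=\{z=0\}$ and the first center is $\{x=y=0\}$. We may assume that $y/x$ is regular at our point, so that $x$ is an equation of $Z_1$. The form $\dd x/x$ is logarithmic and has a nonzero residue. By transversality, $\dd x/x$ and the $\dd z_i$ are completed to a basis of the ambient logarithmic forms by one further form $\theta$. Write
\[
\dd(y/x)=\alpha\,\frac{\dd x}x+\sum_i\beta_i\,\dd z_i+g\,\theta
\]
with regular coefficients, and put
\[
e_1=\dd y-(y/x+\alpha)\,\dd x-x\sum_i\beta_i\,\dd z_i=xg\,\theta,\qquad e_2=\dd x .
\]
Together with $\dd\ell$ and the $\dd z_i$ these give bases as in a). Comparing determinants shows that $x^2g$ is an equation of $K_{S'/\Pi}+B$. Hence $g$ is an equation of $G_1$, which proves a). Along the exceptional curves, $e_1$ and $e_2$ span the conormal space of $\{x=y=0\}$ at $p$.

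The strict transform of the exceptional curve of $p$ occurs neither in $G_1$ nor in $\sum\sigma_qE_q$. Let $F$ be any other exceptional curve over $p$, and let $v=\ord_F$. The points $q$ with $v(E_q)>0$ form a chain $p,q_1,\dots,q_l$, and those proximate to $p$ are $q_1,\dots,q_j$ for some $j\geq1$. There is a constant $c$ with $v(y/x-c)\geq v(E_{q_1})$. Logarithmic vector fields on $S'$ do not decrease $v$, so $v(\alpha)$ and $v(g)$ are both at least $v(E_{q_1})$. In particular $e_1=\dd y-c\,\dd x$ along $F$, which completes the proof of b).

Since $v(E_p)=\sum_{i\leq j}v(E_{q_i})$, we have $v(G_1)=1+\sum_{i>j}v(E_{q_i})$. The points $q_2,\dots,q_j$ are special, and therefore
\[
v\Big(\sum_q\sigma_qE_q\Big)\leq\frac12\,v(E_{q_1})+\frac12\sum_{i>j}v(E_{q_i})\leq v(G_1).
\]
As $C_I$ occurs in $G_1$ with coefficient $1$, this proves c).
\end{proof}

\section{Subspaces of Small Weight}\label{sec:sub}

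We now fix a level $\tau$ and study subspaces of $V\otimes\C(\Pi)$. We first show that the transcendence degree is small if a subspace of small weight contains each $\dd P_a$ along $C_a$. Afterwards we construct subspaces that do this for a fixed proportion of the curves.

\subsection{Weights and Transcendence Degree}

\begin{defn}
Let $U\subseteq V\otimes\C(\Pi)$ be a subspace of dimension $r$. Its Pl\"ucker coordinates form a section
\[
\gamma_U\in{\textstyle\bigwedge^r}V\otimes H^0(S_\tau,\cO(M_U))
\]
with finitely many zeros, where $M_U=-c_1(\cV\cap U)$. In particular $M_U$ is nef. The \emph{weight} of $U$ is $w(U)=M_U\cdot N\geq0$. An index $a\in A$ is \emph{invariant} for $U$ if $\gamma_U\wedge\dd P_a$ vanishes on $C_a$, that is, if $\dd P_a$ lies in the fiber of $\cV\cap U$ at the generic point of $C_a$. The set of indices that are not invariant is denoted by $I(U)$.
\end{defn}

For two subspaces we have
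\begin{equation}\label{eq:add}
I(U+U')\subseteq I(U)\cap I(U'),\qquad w(U+U')\leq w(U)+w(U').
\end{equation}
The inclusion is clear. The inequality holds because the map $(\cV\cap U)\oplus(\cV\cap U')\to\cV\cap(U+U')$ has torsion cokernel, and its kernel has degree $-w(U\cap U')\leq0$.

\begin{lem}\label{lem:weight}
Let $U\subseteq V\otimes\C(\Pi)$ be a subspace. For distinct $a_1,\dots,a_j\in A$, the rational section
\[
\gamma_U\wedge\frac{\dd P_{a_1}}{P_{a_1}}\wedge\dots\wedge\frac{\dd P_{a_j}}{P_{a_j}}
\]
of $\bigwedge^{\dim U+j}V\otimes\cO(M_U-jH)$ on $S_\tau$ has its poles bounded by $C_{I(U)}+2K$. Moreover,
\begin{equation}\label{eq:weight}
(n-\dim U)\,s\leq w(U)+\mu(I(U))+2h .
\end{equation}
\end{lem}

\begin{proof}
There is at most a simple pole along $C_a$, and none if $a$ is invariant. Let $F$ be an exceptional curve of $S_\tau$. At its generic point all $\dd P_a/P_a$ lie in the bundle $\cV^{\log}$ belonging to $I=A$ and $\cK'=\cK$. By Lemma \ref{lem:normal} the length of $\cV^{\log}/\cV$ at this point is $1+\ord_FK\leq2\ord_FK$. This length bounds the pole order of every exterior product of sections of $\cV^{\log}$, which proves the first claim.

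For the second we may assume $j=n-\dim U\geq0$. Then the $a_i$ can be chosen so that the section is nonzero. Hence $M_U+C_{I(U)}+2K-jH$ is effective, and we intersect it with $N$.
\end{proof}

\subsection{Differentials with Fractional Poles}

\begin{constr}\label{con:E}
Let $I\subseteq A$, and let $\cK'$ be adapted to $I$ and contain all heavy points. For $q\in\cK'$ let $0\leq y_q\leq\tau$ be rational numbers that vanish at the special points. With $\varepsilon=1/(2\tau)$ we define $\mathbb Q$-divisors on $S'$ by
\[
Z=\frac\varepsilon2\sum_{p\text{ proper}}y_pE_p,\qquad
G=\varepsilon\,C_I+\varepsilon\sum_{q\text{ infinitely near}}y_qE_q .
\]
Then $0\leq Z\leq Z_1$, and $0\leq G\leq G_1$ by Lemma \ref{lem:normal} c). Choose a finite Galois extension of $\C(\Pi)$ containing sufficiently divisible roots of local equations of the components of $B$. Let $Y$ be the minimal resolution of the normalization of $S'$ in this extension. The Galois group acts on $Y$, and $Z$ and $G$ pull back to integral divisors. We omit pullbacks from the notation and divide all intersection numbers on $Y$ by the degree of $Y\to S'$. On $Y$ we define
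\[
\cE'=\cV^{\log}\cap\cV(Z),\qquad \cE=\cE'+\cV^{\log}(Z+G-Z_1-G_1).
\]
If $x'$ and $g'$ are local equations of $Z$ and $G$, then in the notation of Lemma \ref{lem:normal} these sheaves have the bases
\[
e_1/x',\ e_2/x',\ e_3,\dots\qquad\text{and}\qquad e_1/x'g',\ e_2/x',\ e_3,\dots,
\]
respectively. So $\cE$ is a Galois invariant vector bundle containing $\cV$. For a subspace $U\subseteq V\otimes\C(\Pi)$ we write $\cE\cap U$ for its intersection with $U\otimes\C(Y)$.\hfill$\lozenge$
\end{constr}

\begin{prop}\label{prop:chern}
In the situation of Construction \ref{con:E}, put
\[
\phi_q=\begin{cases}
m_q(I)\,y_q-\frac12y_q^2-m_q(I)&\text{if $q$ is proper,}\\[2pt]
2m_q(I)\,y_q-y_q^2-m_q(I)&\text{if $q$ is infinitely near.}
\end{cases}
\]
\begin{enumerate}[label=\alph*)]
\item We have $2\ch_2(\cE)\geq\varepsilon^2\big(\sum_{q\in\cK'}\phi_q-4\tau\delta s\big)$.
\item For every subspace $U\subseteq V\otimes\C(\Pi)$ we have
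\[
c_1(\cE\cap U)\cdot N\leq-w(U)+\varepsilon\,\mu\big(I\setminus I(U)\big)+\varepsilon\sum_{q\text{ heavy}}y_qm_q .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $F_2\subseteq\cV|_Z$ be the subbundle spanned by $e_1$ and $e_2$, and $F_1\subseteq\cV|_G$ the one spanned by $e_1$. The local bases show that
\[
\cE'/\cV\cong F_2(Z),\qquad \cE/\cE'\cong F_1(Z+G).
\]
A bundle $F$ of rank $r$ on an effective divisor $D$ has $2\ch_2(F)=2\deg F-rD^2$ as a sheaf on $Y$, where the degrees on the components of $D$ are counted with multiplicity. Hence
\[
2\ch_2(\cE)=Z^2+(Z+G)^2+2\deg F_2+2\deg F_1 .
\]
By Lemma \ref{lem:normal} b) we have $\deg F_2=0$, and the line spanned by $e_1$ has degree $0$ on the exceptional curves in $G$ and degree at least $-\delta_a(\delta_a-1)$ on $C_a$. The projection formula gives $2\deg F_1\geq-2\varepsilon\delta s=-4\varepsilon^2\tau\delta s$. Expanding the two squares, and using $C_I^2\geq-\sum_{q\in\cK'}m_q(I)$ from \eqref{eq:inter}, we obtain a).

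For b), note that $c_1(\cE\cap U)-c_1(\cV\cap U)$ is represented by the divisor of the torsion sheaf $(\cE\cap U)/(\cV\cap U)$. This is a subsheaf of $\cE/\cV$, whose divisor is
\[
2Z+G=\varepsilon\,C_I+\varepsilon\sum_{q\in\cK'}y_qE_q .
\]
Suppose the subsheaf is nonzero at the generic point of a curve dominating $C_a$. Clearing the pole of a section of $\cE\cap U$ then gives a section of $\cV\cap U$ whose reduction is a nonzero multiple of $\dd P_a$. So $a$ is invariant for $U$. The claim follows, because $N$ is nef, has degree $0$ on the curves contracted by $Y\to S_\tau$, and satisfies $N\cdot E_q=\max\{m_q-\tau,0\}$.
\end{proof}

\subsection{Bogomolov's Inequality}

Let $Y$ be a smooth complex projective surface and $N$ a nef class with $N^2>0$. Every torsion-free sheaf on $Y$ has a unique Harder--Narasimhan filtration with respect to $N$, and an $N$-semistable torsion-free sheaf of rank $r$ satisfies $2r\ch_2\leq c_1^2$. This is Bogomolov's inequality \cite{Bog79}; see \cite[Sections 2 and 5]{GKP16} for polarizations that are only nef. Suppose the factors of the filtration of a bundle $\cE$ have ranks $r_i$ and slopes $\lambda_i$. Applying the Hodge index theorem to their first Chern classes, we obtain
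\begin{equation}\label{eq:bog}
2\ch_2(\cE)\cdot N^2\leq\sum_i r_i\lambda_i^2 .
\end{equation}

\begin{defn}
The level $\tau$ is \emph{admissible} if $\tau\geq2^{20}$ and $\mu\geq2^{20}\tau\delta s$. A \emph{double point} is a proper point $p$ with $m_p=2$. For $I\subseteq A$ we put
\[
b(I)=\sum_q m_q(I)\big(m_q(I)-1\big),
\]
where $q$ runs over the light points that are not double points. We call $I$ \emph{rich} if $3b(I)+\tau h(I)\geq\mu/4$.
\end{defn}

\begin{prop}\label{prop:SG}
Let $\tau$ be admissible and let $I\subseteq A$ be rich. Then there is a subspace $U\subseteq V\otimes\C(\Pi)$ with
\[
\dim U\leq2^{20},\qquad w(U)\leq\mu/\tau,\qquad \mu\big(I\setminus I(U)\big)\geq2^{-10}\mu .
\]
\end{prop}

\begin{proof}
Put $\xi=2^{-12}$. Let $\mathcal P$ be the set of light proper points with $m_p(I)=2<m_p$. Then $b(I)=b'+2|\mathcal P|$, where $b'$ is the contribution of the light points that are infinitely near or have $m_q(I)\geq3$.

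We first enlarge $I$ slightly, in order to turn some points of $\mathcal P$ into triple points. Assign each point of $\mathcal P$ to one index $a\notin I$ whose curve contains it, and let $b_a$ be the number of points assigned to $a$. Order $A\setminus I$ by decreasing $b_a/\mu(a)$, and let $J$ be the shortest initial segment with $\sum_{a\in J}b_a\geq\xi|\mathcal P|$. Without its last element, $J$ accounts for less than the fraction $\xi$ of $\sum_a b_a$, and hence for at most the fraction $\xi$ of $\mu(A\setminus I)$. By Lemma \ref{lem:mass} and admissibility,
\begin{equation}\label{eq:small}
\mu(J)\leq\xi\mu+\delta s\leq2\xi\mu,\qquad \xi\tau h\leq2\xi\mu .
\end{equation}

Let $I'=I\cup J$ and $m_q'=m_q(I')$. Let $\cK'$ consist of the proper points that are heavy or have $m'_p\geq2$, and of all points over them. It is adapted to $I'$ and contains all heavy points, as well as all points contributing to $b(I)$. We apply Construction \ref{con:E} to $I'$ with
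\[
y_q=\begin{cases}
0&\text{if $q$ is special,}\\
m_q'&\text{if $q$ is light and not special,}\\
\xi\tau&\text{if $q$ is heavy and not special.}
\end{cases}
\]
The numbers $\phi_q$ for $q\in\cK'$ are estimated as follows.
\begin{itemize}
\item At a light proper point, $\phi_p=\frac12m_p'(m_p'-2)\geq0$. This is at least $\frac14m_p(I)(m_p(I)-1)$ if $m_p(I)\geq3$, and at least $\frac32$ if $p\in\mathcal P\cap C_J$.
\item At a light infinitely near point that is not special, $\phi_q=m_q'(m_q'-1)\geq m_q(I)(m_q(I)-1)$.
\item At a heavy point that is not special, $\phi_q\geq\xi\tau\,m_q(I)-\xi^2\tau m_q-m_q$, since $\tau<m_q$.
\item At a special point, $\phi_q=-m_q'$. This falls short of the relevant one of the last two lower bounds by at most $\tau m_q$. By Lemma \ref{lem:nef} a) the total loss is at most $\tau\delta s$.
\end{itemize}
Proposition \ref{prop:chern} a) therefore yields
\[
2\varepsilon^{-2}\ch_2(\cE)\geq\Big(\tfrac14b'+\tfrac32\xi|\mathcal P|+\xi\tau h(I)\Big)-\Big(\xi^2\tau h+h+5\tau\delta s\Big).
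\]
The first bracket is at least $\frac\xi4\big(3b(I)+\tau h(I)\big)\geq2^{-16}\mu$. By Lemma \ref{lem:mass} and admissibility, the second is at most $(2^{-23}+2\cdot2^{-20}+5\cdot2^{-20})\mu<2^{-17}\mu$. Since $N^2\geq\mu$, inequality \eqref{eq:bog} gives
\[
\sum_i r_i\lambda_i^2\geq2^{-17}(\varepsilon\mu)^2 .
\]

By Proposition \ref{prop:chern} b) and \eqref{eq:small}, every subspace $U$ satisfies
\begin{equation}\label{eq:deg}
c_1(\cE\cap U)\cdot N\leq-w(U)+\varepsilon\,\mu\big(I\setminus I(U)\big)+2^{-10}\varepsilon\mu .
\end{equation}
Taking the whole space for $U$, we see that $\sum_ir_i\lambda_i\leq2\varepsilon\mu$. All $\lambda_i$ are non-negative, because $\cE$ is generically generated by global sections.

Now consider the step of the Harder--Narasimhan filtration made up of the factors with $\lambda_i\geq2^{-19}\varepsilon\mu$. It is Galois invariant, so it equals $\cE\cap U$ for a subspace $U\subseteq V\otimes\C(\Pi)$. Its rank is at most $2^{20}$. The remaining factors contribute at most $2^{-18}(\varepsilon\mu)^2$ to $\sum r_i\lambda_i^2$, so those of $\cE\cap U$ contribute at least this much. Hence
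\[
c_1(\cE\cap U)\cdot N\geq2^{-9}\varepsilon\mu .
\]
Comparing with \eqref{eq:deg}, we find $\mu(I\setminus I(U))\geq2^{-10}\mu$ and $w(U)\leq\varepsilon\mu\leq\mu/\tau$.
\end{proof}

\section{Three-Term Identities}\label{sec:id}

So far the forms $P_a$ have been arbitrary. We now assume that they are the irreducible factors of three pairwise coprime forms $T_1,T_2,T_3$ of the same positive degree with $T_1+T_2+T_3=0$. We will see that Proposition \ref{prop:SG} can then be applied repeatedly until every index is invariant.

\subsection{The Differential of the Pencil}

The next proof combines the logarithmic derivative argument of Mason and Stothers \cite{Mas84,Sto81} with the count of the zeros of a $1$-form on an invariant curve, as in \cite{CLN91}. Both are carried out modulo a subspace.

\begin{prop}\label{prop:rich}
Let $\tau$ be admissible, and let $U\subseteq V\otimes\C(\Pi)$ be a subspace with $w(U)\leq\mu/100$. Then $I(U)$ is empty or rich.
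\end{prop}

\begin{proof}
We work on $S_\tau$, write $I=I(U)$ and $w=w(U)$, and assume $I\neq\emptyset$. Let $L$ be the moving part of the pullback of the pencil spanned by the $T_i$, and regard the $T_i$ as sections of $\cO(L)$. They have finitely many common zeros, so $L$ is nef. Moreover $3L-C_A$ is effective, and thus $L\cdot N\geq\mu/3$.

Because the $T_i$ add up to zero, the expression
\[
\omega=\frac1{T_3}\Big(\frac{\dd T_2}{T_2}-\frac{\dd T_1}{T_1}\Big)
\]
is invariant under cyclic permutations of the indices. It is a rational section of $\cV(-H-L)$, and each $T_i\omega$ is an integral combination of the $\dd P_a/P_a$. At the generic point of every curve one of the $T_i$ generates $\cO(L)$. By Lemma \ref{lem:weight}, multiplying $\gamma_U\wedge\omega$ by the equation of $C_I+2K$ therefore gives a global section $\eta$ of $\bigwedge^{\dim U+1}V\otimes\cO(D)$, where
\[
D=M_U+C_I+2K-L-H .
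\]

For $a\in I$, the restriction of $\eta$ to $C_a$ is generically a nonzero multiple of $\gamma_U\wedge\dd P_a$, because the exponent of $P_a$ in its term is nonzero in $\C$. So $\eta$ does not vanish identically on any component of $C_I$. In particular $D$ is effective, and intersecting with $N$ gives
\begin{equation}\label{eq:mason}
\mu(I)\geq L\cdot N-w-2h .
\end{equation}

Let $\nu$ be the number of double points $p$ with $m_p(I)=2$. At most two of the curves pass through such a point, so one of the $T_i$ does not vanish there. Hence near $p$ the section $\eta$ is a combination, with regular coefficients, of the sections
\[
\Big(\prod_{c\in I}P_c\Big)\,\gamma_U\wedge\frac{\dd P_a}{P_a}.
\]
The curves through $p$ have their indices in $I$. Either there are two of them, or there is a single one $C_a$ and $\dd P_a(p)=0$. In both cases $\eta$ vanishes at $p$. It follows that $D\cdot C_I\geq2\nu$. We have $C_I^2\leq\delta s+b(I)+2\nu$ by \eqref{eq:inter}, and $M_U\cdot C_I\leq w$ because $N-C_I$ is effective. Therefore
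\begin{equation}\label{eq:upper}
L\cdot C_I\leq b(I)+w+2h+\delta s .
\end{equation}

To bound $L\cdot C_I$ from below, let $K_I$ be the sum of the $E_q$ over the heavy points with $m_q(I)>0$. The class $C_I+K_I$ is nef by Lemma \ref{lem:nef} b) with $t=1$, so $(C_I+K_I)\cdot(3L-C_A)\geq0$. Furthermore,
\[
K_I\cdot C_A\geq0,\qquad C_I\cdot C_A=\mu(I)-\tau h(I),\qquad \tau K_I\cdot L\leq L\cdot N,
\]
the last because $N-\tau K_I$ is effective. This gives
\begin{equation}\label{eq:lower}
3L\cdot C_I\geq\mu(I)-\tau h(I)-\frac3\tau\,L\cdot N .
\end{equation}

Combining \eqref{eq:mason}, \eqref{eq:upper}, and \eqref{eq:lower}, and using $h\leq2\mu/\tau$ and $\delta s\leq\mu/\tau$, we conclude that
\[
3b(I)+\tau h(I)\geq\Big(1-\frac3\tau\Big)L\cdot N-4w-8h-3\delta s
\geq\Big(\frac13-\frac1{25}-\frac{20}\tau\Big)\mu\geq\frac\mu4 .\qedhere
\]
\end{proof}

\subsection{The Rank Bound}

\begin{thm}\label{thm:main}
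Let $f_{ij}$ be finitely many nonzero polynomials of degree at most $\delta$, in any number of variables, over a field of characteristic $0$. Suppose that the products $T_i=\prod_jf_{ij}$ for $i=1,2,3$ have no common factor and satisfy $T_1+T_2+T_3=0$. Then the transcendence degree of the $f_{ij}$ is at most $2^{41}\delta$.
\end{thm}

\begin{proof}
Neither the hypotheses nor the conclusion are affected by field extensions, and the coefficients generate a field that embeds into $\C$. So we may work over $\C$. We may also assume that there are at least two variables and that the $T_i$ are not all constant. Homogenize the $T_i$ to their maximal degree. They remain without common factor, and hence are pairwise coprime. Let $(P_a)_{a\in A}$ be their irreducible factors. These have degree at most $\delta$, and their transcendence degree $n$ is at least that of the $f_{ij}$.

First take the level $\tau=2^{20}$. If $\mu\leq2^{40}\delta s$, then \eqref{eq:weight} for $U=0$ gives $ns\leq\mu+2h\leq2\mu$, and we are done. Otherwise consider
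\[
\frac\mu{\tau\delta s}=\frac{s^2-\sum_qm_q\max\{m_q-\tau,0\}}{\tau\delta s}
\]
as a function of $\tau$. It is continuous, exceeds $2^{20}$ at $\tau=2^{20}$, and tends to $0$. Thus we can fix a rational $\tau\geq2^{20}$ with
\[
2^{20}\tau\delta s\leq\mu\leq2^{21}\tau\delta s .
\]
This level is admissible.

Starting with $U_0=0$, we construct subspaces $U_j$ with
\[
\dim U_j\leq2^{20}j,\qquad w(U_j)\leq j\mu/\tau,\qquad \mu(I(U_j))\leq(1-2^{-10}j)\,\mu .
\]
Suppose that $I(U_j)$ is not empty. Then $\mu(I(U_j))>0$, so $j<2^{10}$ and $w(U_j)\leq\mu/100$. By Proposition \ref{prop:rich} the set $I(U_j)$ is rich. Let $U$ be the subspace that Proposition \ref{prop:SG} provides for it. By \eqref{eq:add} we can take $U_{j+1}=U_j+U$.

After $j\leq2^{10}$ steps we arrive at $I(U_j)=\emptyset$. Now \eqref{eq:weight} and Lemma \ref{lem:mass} give
\[
n\leq2^{30}+\frac{(2^{10}+4)\,\mu}{\tau s}\leq2^{30}+2^{32}\delta\leq2^{41}\delta .\qedhere
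\]
\end{proof}

\section{Applications}\label{sec:app}

In \cite{PS21,GOS25} the rank of an identity is measured by the dimension of the linear span of its factors. Theorem \ref{thm:main} gives a singly exponential bound for this quantity.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:main}, the $f_{ij}$ span a vector space of dimension at most $2^{43\delta}$.
\end{cor}

\begin{proof}
We may again work over $\C$ and assume $\delta\geq1$. Let $r$ be the transcendence degree of the $f_{ij}$. A general affine subspace of dimension $r$ dominates the closure of the image of the map given by the $f_{ij}$. So restriction to this subspace is injective on their span, which therefore has dimension at most
\[
\binom{r+\delta}\delta\leq\Big(\frac{e(r+\delta)}\delta\Big)^\delta\leq2^{43\delta}.\qedhere
\]
\end{proof}

It remains to see that the order of growth in Theorem \ref{thm:main} is correct.

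\begin{example}
The classical desmic identity reads
\begin{align*}
16\,tuvw={}&(t+u+v+w)(t+u-v-w)(t-u+v-w)(t-u-v+w)\\
&-(t+u+v-w)(t+u-v+w)(t-u+v+w)(t-u-v-w).
\end{align*}
Substitute for each of $t,u,v,w$ a product of $\delta$ variables, using $4\delta$ distinct variables in total. The left side becomes a product of $4\delta$ variables. The eight factors on the right have degree $\delta$, and none of them is divisible by a variable. We obtain a simple identity with three terms whose factors have transcendence degree $4\delta$.
\end{example}

\begin{cor}
Over every field of characteristic $0$, the largest transcendence degree $R(\delta)$ of a simple three-term identity with factors of degree at most $\delta$ satisfies $4\delta\leq R(\delta)\leq2^{41}\delta$.\hfill$\square$
\end{cor}

\begin{rem}
The assumption on the characteristic cannot be dropped: in characteristic $2$ there are simple three-term identities of unbounded rank already for $\delta=1$ \cite{KS07}. The restriction to three terms enters in Proposition \ref{prop:rich}. An identity with $k$ terms need only force incidences in codimension $k-1$, and for $k\geq4$ these are missed by a general plane.
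\end{rem}

\end{document}
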